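\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}

\def\CC{{\mathbb C}}\def\FF{{\mathbb F}}\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}\def\ZZ{{\mathbb Z}}
\def\ra{\rightarrow}\def\lra{\longrightarrow}
\def\cO{\mathcal{O}}\def\cN{\mathcal{N}}\def\cK{\mathcal{K}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}\def\cQ{\mathcal{Q}}\def\cE{\mathcal{E}}
\def\Det{\mathrm{Det}}

\begin{document}

\title[On a rank two bundle on a cubic sevenfold]
{On a rank two bundle on a cubic sevenfold, \linebreak and the number of Cartan representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Fermat cubic sevenfold in characteristic two carries a stable
vector bundle of rank two. Hartshorne's splitting conjecture therefore does not
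extend to smooth hypersurfaces in positive characteristic. The bundle has the
Chern classes of the Horrocks--Mumford bundle, and its symmetry group is Janko's
sporadic group $J_3$. It comes from a description of the Fermat cubic as a
linear section of the $E_6$-invariant Cartan cubic. By lifting this description
we prove that a general complex cubic sevenfold is such a section in at least
$2^{29}\cdot 3^7\cdot 5\cdot 7\cdot 11\cdot 43>10^{16}$ inequivalent ways.
\end{abstract}

\maketitle

\section{Introduction}

Vector bundles of rank two become very hard to find as the dimension of the base
grows. On $\PP^4$ there is the bundle of Horrocks and Mumford \cite{hm}, and
there are further examples in positive characteristic \cite{kpr}. In dimension
five one has the Cayley bundles on the quadric \cite{ot}, and Tango's bundle on
$\PP^5$ in characteristic two \cite{ta}. Hartshorne conjectured that on $\PP^n$,
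for $n\ge 7$, every rank two bundle is a sum of line bundles \cite{ha}; see
\cite{rr} for a recent account of the known examples. The Lefschetz theorems
make it natural to ask the same question for smooth hypersurfaces and complete
intersections. To our knowledge, no indecomposable rank two bundle has been
found on any of them in dimension six or more, in any characteristic.

In this paper we construct one in dimension seven. Let $X\subset\PP^8$ be the
Fermat cubic over an algebraically closed field of characteristic two, and let
$h$ be its hyperplane class. We prove in Theorem \ref{bundle} that $X$ carries a
{\it stable vector bundle of rank two} whose Chern classes are, after a twist,
$$c_1=-h,\qquad c_2=4h^2.$$
These are the values for the Horrocks--Mumford bundle. Like the latter, our
bundle is very symmetric: its stabilizer in $\mathrm{Aut}(X)=PGU_9(2)$ is the
third Janko group $J_3$, of order $50\,232\,960$ (Theorem \ref{janko}).

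The construction starts from the work of Iliev and Manivel \cite{im} on
{\it Cartan representations}. These are the descriptions of a cubic as a linear
section of the Cartan cubic, the hypersurface of $\PP^{26}$ preserved by $E_6$.
Over the complex numbers, Iliev and Manivel attach to a Cartan representation of
a smooth cubic sevenfold two bundles, of ranks nine and eighteen. The first was
studied further in \cite{ma,ks}; we use the second. In characteristic two it is
symplectic, because the polarization of a cubic form is then alternating. For
the Fermat cubic this polarization is zero, so that the twisted tangent bundle
of the ambient $\PP^8$ becomes an isotropic subbundle of rank eight. Symplectic
reduction leaves a bundle of rank $18-2\cdot 8=2$. All this requires a Cartan
representation of the Fermat cubic in characteristic two, and we write one down
in Proposition \ref{section}.

The same representation has a consequence over $\CC$. It is shown in \cite{im}
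that a general complex cubic sevenfold has a finite, non zero number $\nu$ of
Cartan representations. The authors ask for the value of $\nu$, and in
particular whether $\nu=1$, which would give a canonical form for cubics in nine
variables. We show that the translates of our representation by $PGU_9(2)$ all
deform to the generic cubic in characteristic zero, and remain distinct. This
yields (Theorem \ref{count})
$$\nu\;\ge\;[PGU_9(2):J_3]\;=\;19\,437\,832\,812\,625\,920 .$$

We do not prove that this bound is the exact value of $\nu$, and Hartshorne's
conjecture for projective space itself is left open. The embedding of $J_3$ in
$E_6$ is taken from Aschbacher \cite{as2}, and the nine dimensional unitary
representation of its triple cover is well known in finite group theory
\cite{atlas,jlpw}. These results are used to identify the symmetry group. The
construction of the bundle does not depend on them.

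\section{A Cartan representation of the Fermat sevenfold}\label{cartan}

Cartan's equation for the invariant cubic has one variable for each of the $27$
lines on a cubic surface, and one monomial for each of the $45$ tritangent
planes. We will arrange the lines into three cycles of length nine. In the
resulting coordinates the section we need is given by very simple equations.

In Sections \ref{cartan} to \ref{sym} the base field $k$ is algebraically closed
of characteristic two.

\subsection{The Cartan cubic in characteristic two}\label{basics}

Over $\ZZ$, the Cartan cubic can be defined on triples of $3\times 3$ matrices by
\begin{equation}\label{integral}
\Det(P,Q,R)=\det P+\det Q+\det R-\mathrm{trace}(PQR).
\end{equation}
This is a sum of $45$ squarefree monomials with coefficients $\pm1$. Call the
variables {\it points}, and the triples of variables appearing in a monomial
{\it lines}. They form a generalized quadrangle of order $(2,4)$: each line has
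three points, each point is on five lines, two points are on at most one line,
and a point outside a line is collinear with exactly one point of that line.
Such a quadrangle is unique up to isomorphism \cite[5.3.2]{pt}. Over $k$ the
signs disappear, so the quadrangle determines the cubic.

Let $J=k^{27}$, with basis $(e_p)$ indexed by the points. For $x,y,z\in J$ we
denote by $x^\#\in J^\vee$ the differential of $\Det$ at $x$, and we let
$$x\times y=(x+y)^\#-x^\#-y^\#,\qquad (x,y,z)=\langle x\times y,z\rangle .$$
Thus $e_p\times e_q=e_r^\vee$ if $\{p,q,r\}$ is a line, and $e_p\times e_q=0$ if
there is no such line. The trilinear form $(x,y,z)$ is symmetric. It is also
alternating, since $x\times x=2x^\#=0$.

We use the following standard facts, for which we refer to \cite{as1}. The group
$G\subset GL(J)$ preserving $\Det$ is the simply connected group of type $E_6$.
Its diagonal elements form a maximal torus $T$, and the roots are the
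differences of the weights of two non-collinear points. The group $G$ has three
orbits in $\PP(J)$. They consist of the vectors of {\it rank one} ($x^\#=0$), of
{\it rank two} ($x^\#\ne 0$ and $\Det(x)=0$), and of {\it rank three}
($\Det(x)\ne0$).

\begin{lemm}\label{kernel}
For $x\in J$, let $N_x$ be the kernel of $y\mapsto x\times y$.
\begin{enumerate}
\item If $x$ has rank three, then $N_x=kx$.
\item If $x$ has rank two, then $N_x$ has dimension nine. There is a quadratic
form $q_x$ on $N_x$ such that $y^\#=q_x(y)\,x^\#$ for all $y\in N_x$, and the
radical of its polar form is $kx$.
\end{enumerate}
\end{lemm}

\proof Fix a line $\{p,q,r\}$. The other $24$ points are divided into three sets
$\Pi_p,\Pi_q,\Pi_r$, according to the point of the line with which they are
collinear. Each set consists of four pairs $\{s,s'\}$, cut out by the four other
lines through that point. Two points of the same set are collinear only if they
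form one of these pairs.

In the first case we may take $x=e_p+e_q+e_r$. Then $x\times e_s=e_{s'}^\vee$ for
the $24$ points $s$. Moreover $x\times e_p=e_q^\vee+e_r^\vee$, and similarly for
$q$ and $r$. So the kernel is $kx$.

In the second case we may take $x=e_p+e_q$, with $x^\#=e_r^\vee$. Then
$x\times e_s$ equals $e_{s'}^\vee$ for $s\in\Pi_p\cup\Pi_q$, and vanishes for
$s\in\Pi_r$. Moreover $x\times e_p=x\times e_q=e_r^\vee$ and
$x\times e_r=e_p^\vee+e_q^\vee$. Hence $N_x$ consists of the vectors
$y=\lambda x+\sum_{s\in\Pi_r}y_se_s$, and for these
$$y^\#=\Big(\lambda^2+\sum_{\{s,s'\}\subset\Pi_r}y_sy_{s'}\Big)\,e_r^\vee .$$
The assertions follow. \qed

\subsection{Cyclic coordinates}

\begin{lemm}\label{cyclic}
The variables can be labelled $a_i,b_i,c_i$, with $i\in\ZZ/9$, so that
\begin{eqnarray*}
\Det &=& \sum_{i=0}^{2}\big(a_ia_{i+3}a_{i+6}+b_ib_{i+3}b_{i+6}+c_ic_{i+3}c_{i+6}\big)\\
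 & & +\sum_{i=0}^{8}\big(a_ia_{i+1}b_i+b_ib_{i+2}c_{i+7}+c_ic_{i+4}a_{i+1}
 +a_ib_{i+4}c_{i+1}\big).
\end{eqnarray*}
\end{lemm}

\proof We must check that these $45$ monomials define a generalized quadrangle.
The right hand side is invariant under translation of the indices. Its
derivatives with respect to $a_0$, $b_0$, $c_0$ are
\begin{equation}\label{partials}
\begin{array}{l}
a_3a_6+a_1b_0+a_8b_8+c_3c_8+b_4c_1,\\
b_3b_6+a_0a_1+b_2c_7+b_7c_5+a_5c_6,\\
c_3c_6+b_2b_4+a_8b_3+a_1c_4+a_6c_5.
\end{array}
\end{equation}
Each involves ten distinct variables. So every point is on five lines, and two
points are on at most one line.

It remains to see, for seven lines $\{p,q,r\}$ representing the classes modulo
translation, that the sets $\Pi_p,\Pi_q,\Pi_r$ partition the other points. For
$a_0a_3a_6$, $b_0b_3b_6$ and $c_0c_3c_6$, it suffices to reduce the indices in
(\ref{partials}) modulo three. For the other four lines the sets are as follows,
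where $a_{368}$ stands for $a_3,a_6,a_8$, and so on.
$$\begin{array}{c|c|c|c}
p\,q\,r & \Pi_p & \Pi_q & \Pi_r\\ \hline
a_0a_1b_0 & a_{368}\;b_{48}\;c_{138} & a_{247}\;b_{15}\;c_{024} & a_{5}\;b_{2367}\;c_{567}\\
b_0b_2c_7 & a_{015}\;b_{367}\;c_{56} & a_{237}\;b_{458}\;c_{08} & a_{468}\;b_{1}\;c_{1234}\\
c_0c_4a_1 & a_{68}\;b_{234}\;c_{356} & a_{35}\;b_{678}\;c_{178} & a_{0247}\;b_{015}\;c_{2}\\
a_0b_4c_1 & a_{1368}\;b_{08}\;c_{38} & a_{45}\;b_{1267}\;c_{02} & a_{27}\;b_{35}\;c_{4567}
\end{array}$$
Each row is a partition of the $27$ variables. \qed

\medskip
We denote by $A_i,B_i,C_i$ the basis of $J$ dual to these coordinates.

\subsection{An isotropic section}

Let $L\subset J$ be the span of the nine vectors $A_i+B_i$. It is parametrized
by $a_i=b_i=x_i$ and $c_i=0$. The terms $a_ia_{i+3}a_{i+6}$ and
$b_ib_{i+3}b_{i+6}$ cancel on $L$, so the restriction of $\Det$ is Klein's cubic
form
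$$f=x_0^2x_1+x_1^2x_2+\cdots+x_7^2x_8+x_8^2x_0 .$$
From now on $X\subset\PP(L)$ is the hypersurface $f=0$.

The differential of $f$ is the form $\sum x_i^2y_{i+1}$, which is non-degenerate,
linear in $y$ and Frobenius-linear in $x$. By Lang's theorem every such form is
equivalent to $\sum x_i^2y_i$ (see \cite{be1}). Setting $y=x$, we see that $f$ is
equivalent to $\sum x_i^3$. So {\it $X$ is the Fermat cubic sevenfold}, and the
stabilizer $U\subset GL(L)$ of $f$ is the finite unitary group $GU_9(2)$.

\begin{prop}\label{section}
The subspace $L$ has the following properties.
\begin{enumerate}
\item It contains no vector of rank one, and $(x,y,z)=0$ for $x,y,z\in L$.
\item The $27$ partial derivatives of $\Det$ restrict to linearly independent
quadrics on $L$. Their polar forms span a subspace $M\subset\wedge^2L^\vee$ of
dimension eighteen.
\item The ideal generated by these quadrics contains all cubic forms.
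\end{enumerate}
\end{prop}

\proof A vector of rank one in $L$ would give a singular point of $X$. The
trilinear form vanishes on $L$ because $f$ has no squarefree monomial.

By (\ref{partials}), the restricted derivatives are the translates of
$x_3x_6+x_0x_1+x_8^2$, $x_3x_6+x_0x_1$ and $x_2x_4+x_3x_8$. They span the same
space as the translates of
$$x_0^2,\qquad x_0x_1+x_3x_6,\qquad x_0x_2+x_1x_6 .$$
No monomial appears in two of these $27$ quadrics, which proves (2).

For (3) we only have to consider squarefree monomials, up to translation. Write
$[ijl]$ for $x_ix_jx_l$. There are ten classes, represented by
$$[012],\ [013],\ [014],\ [015],\ [016],\ [017],\ [024],\ [025],\ [026],\ [036].$$
Modulo the ideal, five of them are congruent to multiples of squares:
$$[012]\equiv[116],\quad [013]\equiv[336],\quad [016]\equiv[366],\quad
[026]\equiv[166],\quad [036]\equiv[001].$$
The remaining ones satisfy
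$$[014]\equiv[346],\quad [017]\equiv[367],\quad [015]\equiv[356],\quad
[024]\equiv[146],\quad [025]\equiv[156].$$
The right hand sides are translates of $[013]$, $[016]$, $[017]$, $[026]$ and
$[015]$ respectively. Reading from left to right, we find that all these
monomials lie in the ideal. \qed

\section{The rank two bundle}\label{ranktwo}

The Horrocks--Mumford bundle is the cohomology of a self-dual monad: it is the
reduction of a symplectic bundle of rank twelve by an isotropic subbundle of
rank five \cite{hm}. Our bundle is obtained by the same operation, with the
symplectic bundle now supplied by the Cartan cubic.

\subsection{A symplectic bundle of rank eighteen}

Every point of $X$ has rank two. By Lemma \ref{kernel}, the map
$y\mapsto x\times y$ has constant rank on $X$. Being alternating, it gives an
exact sequence of vector bundles
\begin{equation}\label{hessian}
0\ra\cN\ra J\otimes\cO_X\ra J^\vee\otimes\cO_X(1)\ra\cN^\vee(1)\ra0,
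\end{equation}
where $\cN$ has rank nine. The quotient $\cK=(J\otimes\cO_X)/\cN$ has rank
eighteen, and $(x,\cdot,\cdot)$ induces on it a non-degenerate alternating form
with values in $\cO_X(1)$. The bundles $\cN$ and $\cK$ are the counterparts of
those denoted by $\cE_X^\vee$ and $\cK_X$ in \cite{im}.

A feature of characteristic two is that $\cN$ contains the tautological line
bundle $\cO_X(-1)$. Let $\cW=\cN/\cO_X(-1)$. The vectors $x^\#$ span a copy of
$\cO_X(-2)$ in $J^\vee\otimes\cO_X$. By Lemma \ref{kernel}, the product $\times$
defines a non-degenerate pairing on $\cW$ with values in this line bundle. Hence
\begin{equation}\label{selfdual}
\cW^\vee\simeq\cW(2).
\end{equation}
We write $H^i_*$ for the sum of the $i$-th cohomology groups of all the twists
of a sheaf.

\begin{lemm}\label{cohK}
One has $H^i_*(\cK)=0$ for $1\le i\le4$. Moreover $H^0(\cK(-1))=0$, and the map
$J\ra H^0(\cK)$ is surjective.
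\end{lemm}

\proof On $\PP=\PP(L)$, consider the bundle
$\cQ=(J\otimes\cO_\PP)/\cO_\PP(-1)$, of rank $26$ and determinant $\cO_\PP(1)$.
The product $\times$ induces an alternating map $\delta:\cQ\ra\cQ^\vee(1)$. By
Lemma \ref{kernel} it is invertible outside $X$. Its determinant has degree $24$,
so it equals $f^8$ up to a scalar.

The cokernel of $\delta$ surjects onto its restriction to $X$, which is the rank
eight bundle $\cW^\vee(1)$. Both sheaves have length eight at the generic point
of $X$. The cokernel has projective dimension one, so it has no other associated
point, and the surjection is an isomorphism. We get an exact sequence
$$0\ra\cQ\ra\cQ^\vee(1)\ra\cW^\vee(1)\ra0 .$$

From the definition of $\cQ$ we have $H^i_*(\cQ)=0$ for $1\le i\le6$. The only
non zero group $H^i(\cQ^\vee(j))$ with $1\le i\le 7$ is $H^1(\cQ^\vee(-1))=k$.
By (\ref{selfdual}), the only non zero group $H^i(\cW(j))$ with $1\le i\le5$ is
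therefore $H^1(\cW(1))=k$. The same holds for $\cN$, since $H^i_*(\cO_X)=0$ for
$1\le i\le6$. The lemma now follows from the sequence
$0\ra\cN\ra J\otimes\cO_X\ra\cK\ra0$. \qed

\subsection{Symplectic reduction}

Let $\cT=(L\otimes\cO_X)/\cO_X(-1)$ be the restriction of $T_\PP(-1)$ to $X$. The
inclusion $L\subset J$ induces a map $\cT\ra\cK$.

\begin{lemm}\label{isotropic}
This map identifies $\cT$ with an isotropic subbundle of $\cK$.
\end{lemm}

\proof At $[x]\in X$ its kernel is $(L\cap N_x)/kx$. If $L\cap N_x$ had dimension
at least two, the quadratic form $q_x$ would vanish on a non zero vector of it.
This vector would have rank one, contrary to Proposition \ref{section}. So the
map is injective on every fiber. Its image is isotropic because the trilinear
form vanishes on $L$. \qed

\medskip
We can therefore define a vector bundle $\cF=\cT^\perp/\cT$. It is the cohomology
of the self-dual monad
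$$\cT\lra\cK\lra\cT^\vee(1).$$
Chern classes will be taken in $\ell$-adic cohomology, for an odd prime $\ell$.

\begin{theo}\label{bundle}
The vector bundle $\cF$ on the Fermat cubic sevenfold $X$ has rank two and is
stable. Its Chern classes are $c_1(\cF)=h$ and $c_2(\cF)=4h^2$. Moreover:
\begin{enumerate}
\item $H^1(\cF(j))=0$ for $j<0$, and $H^1(\cF)=\wedge^2L^\vee/M$ has dimension
$18$;
\item $H^2_*(\cF)=H^2(\cF(-2))$ has dimension one;
\item $H^3_*(\cF)=H^4_*(\cF)=0$.
\end{enumerate}
\end{theo}

The twist mentioned in the introduction is $\cF(-1)$.

\proof The rank of $\cF$ is $18-2\cdot8=2$. It inherits from $\cK$ a
non-degenerate alternating form with values in $\cO_X(1)$, so
$\det\cF=\cO_X(1)$.

By (\ref{selfdual}), $\cN^\vee$ and $\cN(2)$ have the same class in K-theory.
Then (\ref{hessian}) gives
$$(1-e^{3h})\,ch(\cN)=27\,(1-e^h).$$
By the weak Lefschetz theorem, multiplication by $h$ is injective on $H^{2i}(X)$
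for $i\le2$. So up to codimension two, $ch(\cN)$ agrees with
$27/(1+e^h+e^{2h})$, that is, with $9-9h+\frac32h^2$. It follows that
$$ch(\cF)=27-ch(\cN)-(9-e^{-h})-(9e^h-e^{2h})=2+h-\tfrac72h^2+\cdots,$$
whence $c_2(\cF)=4h^2$.

To compute the cohomology, let $\cG=\cK/\cT$. There is an extension
\begin{equation}\label{extension}
0\ra\cF\ra\cG\ra\cT^\vee(1)\ra0 .
\end{equation}
The Euler sequence gives $H^i_*(\cT)=0$ for $1\le i\le5$. So all the assertions
of Lemma \ref{cohK} hold with $\cG$ in place of $\cK$. In particular
$H^0(\cF(-1))=0$. Since $\mathrm{Pic}(X)=\ZZ h$ and $c_1(\cF)=h$, this means that
$\cF$ is stable.

The dual Euler sequence gives $H^0(\cT^\vee(j))=0$ for $j\le0$, and
$H^0(\cT^\vee(1))=\wedge^2L^\vee$. The composition
$J\ra H^0(\cG)\ra\wedge^2L^\vee$ sends $z$ to the restriction of
$(\cdot,\cdot,z)$ to $L$, so its image is $M$. This proves (1). Finally, the only
non zero group $H^i(\cT^\vee(j))$ with $1\le i\le6$ is $H^1(\cT^\vee(-1))=k$.
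Since $H^i(\cF(j))\simeq H^{i-1}(\cT^\vee(j+1))$ for $2\le i\le 4$, this proves
(2) and (3). \qed

\begin{coro}
In characteristic two:
\begin{enumerate}
\item every Fermat sevenfold of degree $d\equiv3\pmod 6$ carries an
indecomposable rank two bundle, which remains indecomposable on every smooth
hyperplane section;
\item the Fermat cubic sevenfold contains smooth, connected, subcanonical
subvarieties of codimension two which are not complete intersections, either in
the cubic or in $\PP^8$.
\end{enumerate}
\end{coro}

\proof Write $d=3e$, and pull back $\cF$ by the map that raises the Fermat
coordinates to the power $e$. The resulting bundle has $c_1^2-4c_2=-15e^2h^2$,
while $\cO(a)\oplus\cO(b)$ has $c_1^2-4c_2=(a-b)^2h^2$. The Picard groups
involved are generated by $h$, so (1) follows.

For $m$ large, the sections of $\cF(m)$ generate its first order jets. A general
section then vanishes along a smooth fivefold $Z$, with $\omega_Z=\cO_Z(2m-5)$.
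The Koszul complex gives $H^1(\mathcal I_{Z/X}(j))=H^1(\cF(j-m-1))$. By
Theorem \ref{bundle} this group vanishes for $j=0$, but not for $j=m+1$. So $Z$
is connected and is not projectively normal. \qed

\medskip\noindent {\it Question}. There is no non-constant morphism from $\PP^7$
to $X$, because $H^7(X)\neq0$. Is there one from $\PP^6$? The pull-back of $\cF$
would be an indecomposable rank two bundle on $\PP^6$.

\section{The Janko group}\label{sym}

Janko's third simple group has order $2^7\cdot3^5\cdot5\cdot17\cdot19$. We denote
by $3.J_3$ its perfect triple cover, and we use the following known results.

\begin{itemize}
\item[(J1)] The simple group $E_6(4)$ contains $J_3$ \cite{as2}.
\item[(J2)] In characteristic two, $J_3$ has no non-trivial irreducible
representation of dimension at most $27$. The faithful irreducible
representations of $3.J_3$ of dimension at most $27$ have dimension $9$ or $18$
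\cite{jlpw}.
\item[(J3)] The normalizer in $3.J_3$ of a subgroup of order $19$ is
$3\times(19:9)$. The outer automorphism group has order two, and its non-trivial
element inverts the center \cite{atlas}.
\item[(J4)] The irreducible subgroups of $SU_9(2)$ isomorphic to $3.J_3$ are
maximal in $SU_9(2)$ \cite[Chapter 8]{bhr}.
\end{itemize}

\subsection{The stabilizer of the section}

\begin{prop}\label{contains}
The stabilizer of $L$ in $G$ contains a subgroup $\Gamma\simeq3.J_3$ acting
irreducibly on $L$.
\end{prop}

\proof By (J1) and (J2), $G$ contains a copy $\Gamma$ of $3.J_3$ whose center
consists of scalars, and the composition factors of $\Gamma$ on $J$ have
dimension $9$ or $18$. So $J$ or $J^\vee$ has an irreducible submodule of
dimension nine. After applying a graph automorphism of $G$ if necessary, we may
assume that there is such a submodule $L'\subset J$. We will show that $L'$ is
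conjugate to $L$, by means of an element of order $19$.

The powers $(-2)^i$ for $i=0,\ldots,8$ are congruent modulo $19$ to
$$1,\ 17,\ 4,\ 11,\ 16,\ 6,\ 7,\ 5,\ 9,$$
which are the nine non zero squares. Let $\zeta\in k$ be a primitive $19$-th root
of unity. Let $\sigma$ multiply $A_i$ and $B_i$ by $\zeta^{(-2)^i}$, and $C_i$ by
$\zeta^{-(-2)^i}$. It fixes every monomial in Lemma \ref{cyclic}, so
$\sigma\in T$. One of the two translations $i\mapsto i\pm1$ conjugates $\sigma$
to $\sigma^{-2}$. Let $w$ be its class in the Weyl group. The Weyl group of $E_6$
has a single conjugacy class of elements of order divisible by nine, and their
characteristic polynomial is $t^6+t^3+1$.

\begin{lemm}
After conjugation in $G$, the group $\Gamma$ contains $\sigma$. It then also
contains an element which permutes cyclically the nine lines $kA_i$, and likewise
the nine lines $kB_i$.
\end{lemm}

\proof Let $s\in\Gamma$ have order $19$. We may assume that $s\in T$. By (J3) it
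is conjugate to $s^{-2}$ in $G$, hence also under the Weyl group. A Weyl group
element that does this has order divisible by nine, so after a further
conjugation we may assume that it is $w$. The roots of $t^6+t^3+1$ modulo $19$
are simple. Therefore the eigenspaces of $w$ on the $19$-torsion of $T$ are
lines, and $s$ and $\sigma$ generate the same subgroup.

The only repeated eigenvalues of $\sigma$ occur on the pairs $\{A_i,B_i\}$, and
these are pairs of collinear points. So no root is trivial on $\sigma$, and the
normalizer of $\langle\sigma\rangle$ normalizes $T$. An element of $\Gamma$
conjugating $\sigma$ to $\sigma^{-2}$ thus induces an automorphism of the
quadrangle, which permutes the pairs $\{a_i,b_i\}$ cyclically. It cannot send an
$a_i$ to a $b_j$. Indeed, among the monomials involving none of the variables
$c_l$, three contain $a_i$ and only two contain $b_j$. \qed

\medskip
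The exponents of the eigenvalues of $\sigma$ on $L'$ are non zero, and their set
is stable under multiplication by $-2$. So either $L'$ is spanned by the $C_i$,
or it has a basis of the form $\alpha_iA_i+\beta_iB_i$, $i\in\ZZ/9$. In both
cases, in the corresponding coordinates, the trilinear form restricts to $L'$ as
$$\theta=\sum_{j=0}^2t_j\;x_j\wedge x_{j+3}\wedge x_{j+6}.$$
In the first case $t_j=1$. In the second case
$t_j=\alpha_j\alpha_{j+3}\alpha_{j+6}+\beta_j\beta_{j+3}\beta_{j+6}$.

We claim that $\theta=0$. Otherwise its radical, which is $\Gamma$-stable, is
zero, so that no $t_j$ vanishes. The vectors whose contraction with $\theta$ has
rank at most two then form the union of three subspaces of dimension three. As
$\Gamma$ is perfect it preserves each of them, contradicting irreducibility.

So we are in the second case, and all the $t_j$ vanish. By the lemma, either all
the $\alpha_i$ vanish or none does, and the same holds for the $\beta_i$. The
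equations $t_j=0$ then force all of them to be non zero. The ratios
$r_i=\beta_i/\alpha_i$ define a point of the six dimensional torus
$$T'=\{(r_i)\in(k^*)^9:\ r_jr_{j+3}r_{j+6}=1\ \text{ for } j=0,1,2\}.$$
The torus $T$ acts on these ratios through a homomorphism $T\ra T'$, given by
the differences of the weights of $B_i$ and $A_i$. These differences span a non
zero $w$-stable subspace of the rational character space of $T$. Since
$t^6+t^3+1$ is irreducible over $\QQ$, they span the whole space, and $T\ra T'$
is surjective. So an element of $T$ makes all the $r_i$ equal to one, and sends
$L'$ to $L$. \qed

\subsection{The symmetries of the bundle}

Let $H$ be the stabilizer of $L$ in $G$. For $g\in G$ one has
\begin{equation}\label{equiv}
(gx)^\#={}^tg^{-1}(x^\#).
\end{equation}
By Proposition \ref{section}, the vectors $x^\#$ with $x\in L$ span $J^\vee$. So
$H$ acts faithfully on $L$, and we consider it as a subgroup of $U=GU_9(2)$.

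\begin{theo}\label{janko}
The group $H$ is isomorphic to $3.J_3$, and it consists of the elements
$\gamma\in U$ such that $\gamma^*\cF\simeq\cF$. In particular, the stabilizer of
$\cF$ in $\mathrm{Aut}(X)=PGU_9(2)$ is the Janko group $J_3$.
\end{theo}

\proof Let $H_1$ and $H_2$ be the stabilizers in $U$ of the isomorphism class of
$\cF$, and of the subspace $M\subset\wedge^2L^\vee$. The construction of $\cF$ is
$H$-equivariant, so $\Gamma\subset H\subset H_1$.

Next we show that $\cF$ determines $M$. The sequence
$$0\ra\cF(-2)\ra L\otimes\cF(-1)\ra\cT\otimes\cF(-1)\ra0$$
and Theorem \ref{bundle} show that
$\mathrm{Ext}^1(\cT^\vee(1),\cF)=H^1(\cT\otimes\cF(-1))$ has dimension at most
one. The connecting map $\wedge^2L^\vee\ra H^1(\cF)$ of the extension
(\ref{extension}) has kernel $M$. So this is, up to a scalar, the unique non split
extension of $\cT^\vee(1)$ by $\cF$. Since $\cT^\vee(1)$ is $U$-equivariant, it
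follows that $H_1\subset H_2$.

It remains to prove that $H_2=\Gamma$. Being perfect, $\Gamma$ lies in
$SU_9(2)$. The latter group acts irreducibly on $\wedge^2L^\vee$, so it does not
preserve $M$. By (J4) we get $H_2\cap SU_9(2)=\Gamma$, and therefore $H_2$
normalizes $\Gamma$. It commutes with the center of $\Gamma$, so by (J3) it acts
on $\Gamma$ by inner automorphisms. By Schur's lemma, $H_2$ is generated by
$\Gamma$ and by scalars. The scalars in $U$ are the cube roots of unity, which
already belong to $\Gamma$. \qed

\medskip
The order of $U$ is
$$2^{36}\prod_{i=1}^9\big(2^i-(-1)^i\big)
=2^{36}\cdot3^{13}\cdot5^2\cdot7\cdot11\cdot17\cdot19\cdot43 .$$
So the number of pairwise non isomorphic translates of $\cF$ is
\begin{equation}\label{index}
[U:H]=2^{29}\cdot3^7\cdot5\cdot7\cdot11\cdot43=19\,437\,832\,812\,625\,920 .
\end{equation}

\section{Cartan representations of the general cubic sevenfold}\label{number}

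The $72$ determinantal representations of a smooth cubic surface correspond to
the roots of $E_6$ (see \cite{be2}). On the Fermat surface in characteristic two
they form a single orbit of the automorphism group, and $72$ appears as the
index of the alternating group $A_6$ in $PGU_4(2)$. Here we use the same kind of
specialization in dimension seven.

Let $S$ be the affine space over $\ZZ$ of cubic forms in nine variables. The
integral model (\ref{integral}) defines a morphism of affine spaces over $\ZZ$,
$$\Phi:\mathrm{Hom}(\ZZ^9,\ZZ^{27})\lra S,\qquad u\mapsto\Det\circ u .$$
The difference of their dimensions is $243-165=78=\dim E_6$. The number $\nu$ of
Cartan representations is defined in \cite{im} as the degree of the induced
rational map from $G(9,27)/\!/E_6$ to the moduli space of complex cubic
sevenfolds. A general cubic form is preserved only by the cube roots of unity,
which form the center of $E_6$. So $\nu$ is also the number of irreducible
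components of the geometric generic fiber of $\Phi$, each of which is the closure
of an orbit of dimension $78$.

\begin{theo}\label{count}
A general complex cubic sevenfold has at least
$$[PGU_9(2):J_3]=19\,437\,832\,812\,625\,920$$
inequivalent Cartan representations.
\end{theo}

\proof Take $k=\bar{\FF}_2$, and let $u:k^9\ra J$ be our parametrization of $L$,
so that $\Phi(u)=f$. The differential of $\Phi$ at $u$ sends a linear map
$\varphi$ to the cubic form $\langle u(x)^\#,\varphi(x)\rangle$. It is surjective
by Proposition \ref{section}. Hence $\Phi$ is smooth at $u$, and also at the
points $u\circ\gamma$, $\gamma\in U$, which lie in the same fiber.

Let $R$ be the strict henselization of $S$ at $f$. This is a local domain with
residue field $k$, whose fraction field is algebraic over $\QQ(S)$. Let $K$ be an
algebraic closure of this fraction field. By Hensel's lemma, each $u\circ\gamma$
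lifts to a linear map
$$u_\gamma:R^9\lra R^{27}$$
such that $\Det\circ u_\gamma$ is the universal cubic form. These maps are points
of the geometric generic fiber of $\Phi$.

\begin{lemm}
Suppose that $u_{\gamma'}=g\circ u_\gamma$ for some $g\in E_6(K)$. Then
$\gamma'\in H\gamma$. If $\gamma'=\gamma$, then $g=1$.
\end{lemm}

\proof Choose a valuation ring $R'$ of $K$ dominating $R$, and let $k'\supset k$
be its residue field. The quadratic map $x\mapsto u_\gamma(x)^\#$ has $45$
coefficients, which are vectors in the dual of $(R')^{27}$. By Proposition
\ref{section} and Nakayama's lemma, they generate this module. The same is true
for $\gamma'$. By (\ref{equiv}), which holds over any field, ${}^tg^{-1}$ sends
the first set of coefficients to the second. This proves the last assertion, and
shows in general that $g\in GL_{27}(R')$.

The reduction $\bar g\in GL_{27}(k')$ preserves $\Det$, and
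$u\circ\gamma'=\bar g\circ u\circ\gamma$. Its inverse transpose sends a spanning
set of vectors defined over $k$ to vectors defined over $k$, so $\bar g$ is
defined over $k$. Thus $\bar g\in G$ preserves $L$, on which it acts as
$\gamma'\gamma^{-1}$. \qed

\medskip
By the lemma, the orbit of each $u_\gamma$ has dimension $78$, so it is open in
an irreducible component of the geometric generic fiber. Distinct cosets
$H\gamma$ give distinct orbits, hence distinct components. Therefore
$\nu\ge[U:H]$, and we conclude by (\ref{index}). \qed

\medskip\noindent {\it Remark}. In \cite{im} the dominance of $\Phi$ rests on a
computation with {\sc Macaulay2}. Proposition \ref{section} and the first
paragraph of the proof above give a verification by hand.

\medskip\noindent {\it Question}. Is $\nu$ equal to $[PGU_9(2):J_3]$, as the case
of cubic surfaces suggests? This would follow from two statements that we have
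not proved. The first is that all the Cartan representations of the Fermat
sevenfold in characteristic two are equivalent to translates of ours. The second
is that every Cartan representation of the generic cubic has good reduction when
that cubic specializes to the Fermat cubic.

\begin{thebibliography}{99}

\bibitem{as1} Aschbacher M., {\it The $27$-dimensional module for $E_6$, I},
Invent. Math. {\bf 89} (1987), 159--195.

\bibitem{as2} Aschbacher M., {\it The existence of $J_3$ and its embeddings in
$E_6$}, Geom. Dedicata {\bf 35} (1990), 143--154.

\bibitem{be1} Beauville A., {\it Sur les hypersurfaces dont les sections
hyperplanes sont \`a module constant}, in The Grothendieck Festschrift, Vol. I,
Progr. Math. {\bf 86}, Birkh\"auser 1990, 121--133.

\bibitem{be2} Beauville A., {\it Determinantal hypersurfaces}, Michigan Math. J.
{\bf 48} (2000), 39--64.

\bibitem{bhr} Bray J., Holt D., Roney-Dougal C., The maximal subgroups of the
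low-dimensional finite classical groups, London Math. Soc. Lecture Note Ser.
{\bf 407}, Cambridge University Press 2013.

\bibitem{atlas} Conway J., Curtis R., Norton S., Parker R., Wilson R., Atlas of
finite groups, Oxford University Press 1985.

\bibitem{ha} Hartshorne R., {\it Varieties of small codimension in projective
space}, Bull. Amer. Math. Soc. {\bf 80} (1974), 1017--1032.

\bibitem{hm} Horrocks G., Mumford D., {\it A rank $2$ vector bundle on $\PP^4$
with $15{,}000$ symmetries}, Topology {\bf 12} (1973), 63--81.

\bibitem{im} Iliev A., Manivel L., {\it On cubic hypersurfaces of dimension seven
and eight}, arXiv:1102.3618; Proc. London Math. Soc. {\bf 108} (2014), 517--540.

\bibitem{jlpw} Jansen C., Lux K., Parker R., Wilson R., An atlas of Brauer
characters, Oxford University Press 1995.

\bibitem{ks} Kim Y., Schreyer F.-O., {\it An explicit matrix factorization of
cubic hypersurfaces of small dimension}, arXiv:1905.09626.

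\bibitem{ma} Manivel L., {\it Ulrich and aCM bundles from invariant theory},
arXiv:1803.07857.

\bibitem{kpr} Mohan Kumar N., Peterson C., Rao A.P., {\it Construction of low rank
vector bundles on $\PP^4$ and $\PP^5$}, J. Algebraic Geom. {\bf 11} (2002),
203--217.

\bibitem{ot} Ottaviani G., {\it On Cayley bundles on the five-dimensional
quadric}, Boll. Un. Mat. Ital. A (7) {\bf 4} (1990), 87--100.

\bibitem{pt} Payne S., Thas J., Finite generalized quadrangles, second edition,
European Mathematical Society 2009.

\bibitem{rr} Ran Z., Rathmann J., {\it A family of indecomposable rank-$n$ vector
bundles on $\PP^n\times\PP^n$ in positive characteristics}, arXiv:2503.24339.

\bibitem{ta} Tango H., {\it On morphisms from projective space $\PP^n$ to the
Grassmann variety $Gr(n,d)$}, J. Math. Kyoto Univ. {\bf 16} (1976), 201--207.

\end{thebibliography}

\end{document}
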